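# Spectral edges and homogenization for generic periodic composites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic acoustic, Maxwell and Lamé operators on $\mathbb R^{d_1}\times\mathbb T^{d_2}$, where $d_1\ge1$ and $d_1+d_2$ is two or three. We prove the spectral edge conjecture for composites of two fixed isotropic materials with different moduli and a generic interface: each gap edge is attained by one band, at one pair of quasimomenta $\pm k$, with a nondegenerate Hessian. Moreover, all critical points of the bands are nondegenerate, the bands touch only at Weyl points, and the positive spectrum is absolutely continuous. The same is true for generic isotropic media, whether smooth or merely bounded. For arbitrary elliptic systems $b(D)^*g\,b(D)$, in any dimension, we show that generic edges are simple and nondegenerate. As a result, an operator error estimate of order $\varepsilon$ holds generically at every gap edge.

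## 1. Introduction

Homogenization replaces a finely structured periodic medium by a uniform one. Birman and Suslina [BSu1] explained this as a threshold effect. Up to an error of order $\varepsilon$ in the operator norm, the resolvent of an operator with period $\varepsilon$ is determined by the spectral data at the bottom of the spectrum. Senik [Se] obtained such estimates, with correctors, for non-self-adjoint operators on the cylinder $\Xi=\mathbb R^{d_1}\times\mathbb T^{d_2}$.

In those papers the spectral parameter is fixed, so only the lowest threshold is seen. The other thresholds, and above all the edges of spectral gaps, matter for waves whose length is comparable to the period. Operator estimates at a gap edge were proved for scalar operators by Birman [B] in dimension one and by Birman and Suslina [BSu2] in any dimension. Later work is surveyed in [Do], and Green's functions are treated in [KuR]. In dimensions above one, the edge results rest on an assumption: the edge is attained by a single band, at finitely many quasimomenta, with a nondegenerate Hessian. The *spectral edge conjecture* [Ku, Section 5.9] says that this assumption holds for generic coefficients.

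For the Schrödinger operator $-\Delta+V$, Klopp and Ralston [KR] proved generic simplicity of edges. In the plane, Colin de Verdière [CdV] treated small potentials, Filonov and Kachkovskiy [FK] showed that the global band extrema are isolated, and Parnovski and Shterenberg [PS] achieved nondegeneracy by enlarging the period. Recently Tao and Yang [TY] proved the conjecture for generic bounded $V$ in all dimensions $d\ge2$. Generic band crossings of matrix families were described by Drouot [Dr].

Less is known when the oscillation is in the principal part. For scalar operators, perturbing the coefficient tensor gives results on simplicity of edges [ST] and on absence of flat bands [FB]. The Maxwell spectrum is absolutely continuous for smooth isotropic media [Mo]. To our knowledge, generic nondegeneracy of edges has not been proved for the acoustic, Maxwell or Lamé operators.

These operators present three difficulties. The last two are systems. The coefficients may be rough, in which case unique continuation can fail and flat bands can occur [F]. Finally, in an actual photonic or phononic crystal the materials are given, and only the interface between them can be moved.

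We prove the conjecture for all three operators, with the shape of the interface as the only parameter. We also prove it for generic coefficients in the whole class $b(D)^*g\,b(D)$ of [BSu1]. It follows that, for a generic medium and every gap edge $E>0$,
$$
\Bigl\|(\mathcal A^\varepsilon-\varepsilon^{-2}E-\zeta)^{-1}-\sum_j\mathcal W_j^\varepsilon(\mathcal A_j^0-\zeta)^{-1}(\mathcal W_j^\varepsilon)^*\Bigr\|\le C\varepsilon. \tag{1}
$$
Here the $\mathcal A^0_j$ are scalar elliptic operators with constant coefficients, and the $\mathcal W^\varepsilon_j$ are smoothed multiplications by Bloch waves.

The main tool is homogenization itself. If a degeneracy cannot be removed by small deformations, then an analytic identity between the band functions holds for all nearby shapes. We continue this identity in three steps.

1. Analyticity in the shape carries it along isotopies that draw out thin tentacles and inflate them. It therefore holds for all two-phase media that are $L_1$-close to the original one.
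2. These media include fine laminates. The identity passes to their effective tensors, which fill an open set.
3. Analyticity in the coefficients extends it to all anisotropic media in an $L_1$-ball.

That ball contains media with analytic coefficients, and for these we refute the identity by perturbation theory.

Several ingredients come from elsewhere. The lamination formulas and the oscillating test functions are those of Tartar [T] and of Francfort and Murat [FM]. The expansion in Lemma 2 comes from the theory of exact relations [GMS]. Analytic paths of domains were used to prove genericity in [HJ] and [PrS]. Lemma 7, which shows that a second variation cannot have finite rank, is in the spirit of Henry [H] and Wendl [W].

Section 2 contains the definitions and Section 3 the main results. The proofs are in Section 4.

## 2. Basic definitions and problem formulation

### 2.1. Preliminaries

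Let $d_1\ge1$, $d_2\ge0$, $d=d_1+d_2$ and $\Xi=\mathbb R^{d_1}\times\mathbb T^{d_2}$, with $\mathbb T^{d_2}$ a flat torus. The case $d_2=0$ is that of the whole space. Let $\Lambda\subset\mathbb R^{d_1}$ be a lattice with cell $\Omega_1$, dual lattice $\Lambda^*$ and Brillouin zone $\Omega_1^*$. We regard periodic functions as functions on the flat torus $\Omega=\Xi/\Lambda$, and identify a quasimomentum $k\in\mathbb R^{d_1}$ with $(k,0)\in\mathbb R^d$.

We write $D=-i\nabla$. The inner products $\langle\cdot,\cdot\rangle$ in $\mathbb C^n$ and $(\cdot,\cdot)$ in unweighted $L_2$ are linear in the first argument, and the dot product is bilinear. The space of real symmetric $m\times m$ matrices is $\mathrm{Sym}_m$. "Analytic" means real-analytic. A property is *generic* if it holds outside a meagre set.

### 2.2. Problem formulation

Let $b(\xi)=\sum_l b_l\xi_l$, where the $b_l$ are constant complex $m\times n$ matrices. We allow two cases.

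- *The elliptic case:* $b(\xi)$ is injective for all real $\xi\ne0$.
- *The Maxwell case:* $n=d\in\{2,3\}$ and $b(\xi)u=\xi\times u$. Thus $m=3$ if $d=3$, and $m=1$ if $d=2$.

A *material* is a pair $c=(g,\rho)$ consisting of a positive definite Hermitian $m\times m$ matrix and a positive number. In the Maxwell case $g$ is the inverse permittivity and we always take $\rho=1$. A *medium* $a=(g,\rho)$ is a measurable map from $\Omega$ to a compact set of materials. It defines the self-adjoint operator
$$
\mathcal A=\rho^{-1}b(D)^*g\,b(D)\quad\text{on }L_2(\Xi,\rho\,dx)^n
$$
through the form $(g\,b(D)u,b(D)u)$ on its maximal domain. The Gelfand transform decomposes $\mathcal A$ into fibers $\mathcal A(k)$ on $\Omega$, with forms
$$
\mathfrak a(k)[u]=(g\,b(D+k)u,b(D+k)u).
$$

In the elliptic case, Fourier series give $\|b(D+k)u\|\ge C^{-1}\|(D+k)u\|$. So $\mathfrak a(k)$ has domain $H^1(\Omega)^n$, and the spectrum of $\mathcal A(k)$ consists of eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$. By the min-max principle,
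$$
|\lambda_j(k)^{1/2}-\lambda_j(k')^{1/2}|\le C|k-k'|, \tag{2}
$$
where $C$ depends only on $b$ and the bounds on the medium.

The Maxwell case reduces to the elliptic one by the substitution
$$
b(\xi)u\ \mapsto\ (\xi\times u,\ \xi\cdot u),\qquad g\ \mapsto\ g\oplus\nu,\qquad \nu\in\mathbb N. \tag{3}
$$
By the Helmholtz decomposition, this changes the positive spectrum of $\mathcal A(k)$ only by adding the numbers $\nu|k+\xi|^2$, where $\xi$ runs over the frequencies of $\Omega$. We call these eigenvalues *spurious*. They do not depend on the medium, and for given $k$ they miss a given $E>0$ when $\nu$ is large.

The *dispersion relation* is the set of pairs $(k,E)$ such that $E>0$ is an eigenvalue of $\mathcal A(k)$. If the multiplicity is $r$, then for $k'$ near $k$ exactly $r$ eigenvalues lie near $E$. Taken in increasing order, they are the *branches* through $(k,E)$. For $r=1$ the branch is analytic. The point $(k,E)$ is *extremal* if all its branches have a local minimum at $k$, or all have a local maximum there. The extrema need not be strict.

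A medium is **regular** if every extremal point is simple and its branch has a nondegenerate Hessian there.

For real $b$ and $g$ and for $d\le3$, a medium is **in general position** if it has the following properties.

- **(G1)** Every multiple point $(k,E)$ is a Weyl point. This means that $d_1=3$, $r=2$, and the two branches differ by at least $C^{-1}|k'-k|$ for $k'$ near $k$. In particular, there are no multiple points if $d_1\le2$.
- **(G2)** Every critical point of a simple branch is nondegenerate.
- **(G3)** If $(k,E)$ and $(\tilde k,E)$ are two such critical points, then $\tilde k\equiv\pm k \pmod{\Lambda^*}$.

### 2.3. Families of media

The *classical models* are the following three, with $d\in\{2,3\}$ and real $g$:

- acoustics, where $n=1$ and $b(\xi)=\xi$;
- the Maxwell case;
- elasticity, where $n=d$, $\mathbb R^m=\mathrm{Sym}_d$ and $b(\xi)u=\frac12(\xi u^T+u\xi^T)$.

In the first two models, a material is *isotropic* if $g$ is scalar. In the third, it is isotropic if
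$$
\langle ge,e\rangle=2\mu\,|e-d^{-1}(\operatorname{tr}e)I|^2+\varkappa(\operatorname{tr}e)^2,\qquad e\in\mathrm{Sym}_d,
$$
with shear modulus $\mu>0$ and bulk modulus $\varkappa>0$.

Let $X$ be one of the spaces $L_\infty,C^0,C^1,\dots,C^\infty$ on $\Omega$. We consider three kinds of families $\{a_p\}_{p\in\mathscr P}$.

**(S) Shapes.** In a classical model, fix isotropic materials $c_1=(g_1,\rho_1)$ and $c_2=(g_2,\rho_2)$ with $g_2-g_1$ invertible. Fix a measurable set $\omega\subset\Omega$ with $0<|\omega|<|\Omega|$. Let $\mathscr P$ be the group of $C^q$ diffeomorphisms of $\Omega$, where $q\in\{1,2,\dots,\infty\}$. The medium $a_\Phi$ equals $c_1$ on $\Phi(\omega)$ and $c_2$ elsewhere.

**(I) Isotropic media.** In a classical model, $\mathscr P$ consists of all isotropic media with coefficients in $X$. We may also require that $\rho=1$.

**(A) All media.** For any $b$ as in Section 2.2, $\mathscr P$ consists of all media with coefficients in $X$. We may also require that $g$ be real, that $\rho=1$, or both.

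Each $\mathscr P$ is an open subset of a complete metric space. A generic property therefore holds on a dense set.

### 2.4. Effective operators

Let the medium be regular, and let $E>0$ be an endpoint of a gap in the spectrum of $\mathcal A$. Set $\Sigma=[0,\infty)$ if the gap lies below $E$, and $\Sigma=(-\infty,0]$ if it lies above.

No branch enters the gap, so every point $(k,E)$ of the dispersion relation is extremal. By regularity these points are isolated, and modulo $\Lambda^*$ there are finitely many of them, say $(k_j,E)$. Let $S_j$ be the Hessian of the branch at $k_j$, and let $u_j$ be a normalized eigenfunction of $\mathcal A(k_j)$ with eigenvalue $E$. The effective operator $\mathcal A^0_j$ acts on $L_2(\mathbb R^{d_1})$ and has the symbol $\frac12\langle S_j\xi,\xi\rangle$. Its spectrum is $\Sigma$.

Let $\mathcal A^\varepsilon$ be the operator on $\varepsilon\Xi=\mathbb R^{d_1}\times\varepsilon\mathbb T^{d_2}$ given by the medium $a(x/\varepsilon)$. Unlike [Se], we scale all the variables. As in [Se], let $\mathcal P^\varepsilon$ be the Fourier multiplier whose symbol is the indicator of $\varepsilon^{-1}\Omega_1^*$. Put
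$$
(\mathcal W_j^\varepsilon f)(x)=\varepsilon^{-d_2/2}|\Omega_1|^{1/2}e^{ik_j\cdot x/\varepsilon}u_j(x/\varepsilon)\,(\mathcal P^\varepsilon f)(x_1),
$$
where $x_1$ is the $\mathbb R^{d_1}$-component of $x$. This is a partial isometry, even if $u_j$ is unbounded.

### 2.5. An example

Take $\Xi=\mathbb R^3$, and let $\omega$ be a periodic array of dielectric balls or rods in air. The Maxwell operator of this photonic crystal belongs to a family of type (S). Our results apply after a suitable, arbitrarily $C^\infty$-small deformation of $\omega$, with the lattice and both materials unchanged.

The two polarizations of a planar photonic crystal are the acoustic and Maxwell models with $d=2$, so both are covered. Planar two-phase crystals with gaps are constructed in [FiK].

## 3. Main results

**Theorem 1.** *For each classical model, a generic medium in a family of type* (S) *or* (I) *is regular and in general position.*

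**Theorem 2.** *Let $b$ be an elliptic symbol in any dimension, or the Maxwell symbol. Then a generic medium in a family of type* (A) *is regular.*

**Theorem 3.** *Let the medium be regular. Then the spectrum of $\mathcal A$ in $(0,\infty)$ is purely absolutely continuous. If $E>0$ is an endpoint of a gap and $\zeta\in\mathbb C\setminus\Sigma$, then* (1) *holds for all sufficiently small $\varepsilon$, with $C$ independent of $\varepsilon$.*

*Remark 1.* By Section 2.4, Theorems 1 and 2 contain the spectral edge conjecture for these families. In Theorem 1, property (G3) shows in addition that each edge is attained at a single pair $\pm k$. The sum in (1) then has at most two terms.

*Remark 2.* Genericity cannot be dropped. Homogeneous media are not in general position, and the media of [F] are not regular. The deformations in (S) are allowed to break any point symmetry of the crystal.

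*Remark 3.* The condition on $g_2-g_1$ in (S) means that $g_1\ne g_2$ in the acoustic and Maxwell models, and that both moduli differ in elasticity. The contrast is otherwise arbitrary. We make no claim when this condition fails.

*Remark 4.* Once regularity is known, Theorem 3 follows by standard arguments; compare [BSu2]. The substance of the paper is in Theorems 1 and 2.

## 4. Problem on the fundamental domain

Fix one of the families and a rational $\alpha\in(0,1)$. In the Maxwell case also fix $\nu$ and make the substitution (3). The letter $m$ still denotes the size of the original $g$, and perturbations of $g$ are extended by zero.

Let $\mathbb E$ be the real affine space of pairs $(g,\rho)$ with $g\in\mathrm{Sym}_m$, or with $g$ Hermitian if the family contains complex media. Here $\rho$ is arbitrary, unless the density is the same constant throughout the family, in which case $\rho$ is that constant. Let $\mathscr G$ be the set of $\mathbb E$-valued media such that $\alpha'\le g,\rho\le1/\alpha'$ for some $\alpha'>\alpha$. This set is convex and open in the $L_\infty$ norm.

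We say that $a_N\to a$ *spectrally* in $\mathscr G$ if $\lambda_j(k;a_N)\to\lambda_j(k;a)$ for all $j$ and $k$. By (2), this convergence is locally uniform in $k$ and is given by a pseudometric.

### 4.1. Laminates

Laminates will be needed only for the classical models. For a unit vector $\xi$, put
$$
\Gamma_g(\xi)=B(B^TgB)^{-1}B^T,
$$
where the columns of $B$ form a basis of the range of $b(\xi)$. Let $c=(g,\rho)$ and $c'=(g',\rho')$ be materials, and let $\Delta=g'-g$. Their *simple laminate*, with normal $\xi$ and fraction $\theta$ of $c'$, is the material
$$
g^0=g+\theta\Delta-\theta(1-\theta)\,\Delta\,\Gamma_{g+(1-\theta)\Delta}(\xi)\,\Delta,\qquad \rho^0=(1-\theta)\rho+\theta\rho'. \tag{4}
$$
Equivalently, let $\hat g$ be the $1$-periodic function equal to $g'$ on $[0,\theta)$ and to $g$ on $[\theta,1)$. Then
$$
\langle g^0e,e\rangle=\min_{w\text{ periodic}}\int_0^1\langle\hat g\,(e+b(\xi)w'),\,e+b(\xi)w'\rangle\,dt. \tag{5}
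$$
Hence lamination preserves the bounds that define $\mathscr G$. It also commutes with (3), because the range of the extended symbol is $\operatorname{Ran}b(\xi)\oplus\mathbb R$. If $\Delta$ is invertible, Woodbury's identity turns (4) into
$$
g^0=g+\theta\bigl(\Delta^{-1}+(1-\theta)\Gamma_g(\xi)\bigr)^{-1} \tag{6}
$$
and shows that the inverse exists for $0\le\theta\le1$.

A *step* medium is one that is constant on each of finitely many convex polytopes partitioning a fundamental parallelepiped. Suppose that each of its values is given as a simple laminate. Its *$N$th layering* equals, on each polytope, $c'$ where the fractional part of $N\xi\cdot x$ is less than $\theta$, and $c$ elsewhere. This is again a step medium.

**Lemma 1.** *Let $a_N,a\in\mathscr G$. If $a_N\to a$ in $L_1$, or if $a_N$ is the $N$th layering of $a$, then $a_N\to a$ spectrally.*

*Proof.* Fix $k$ and write $\mathbf b=b(D+k)$. In both cases $\rho_N\to\rho$ weakly-$*$, and the embedding $H^1\subset L_2$ is compact. By the min-max principle, it is enough to prove $\Gamma$-convergence of the forms:

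(i) $\liminf\mathfrak a_N[u_N]\ge\mathfrak a[u]$ whenever $u_N\rightharpoonup u$ in $H^1$;

(ii) each $u\in H^1$ is the $L_2$-limit of some $u_N$ with $\limsup\mathfrak a_N[u_N]\le\mathfrak a[u]$.

In the first case, (i) holds because $g_N^{1/2}\mathbf bu_N\rightharpoonup g^{1/2}\mathbf bu$, and (ii) holds with $u_N=u$.

In the second case, write the minimizer in (5) as $W(t)e$ and set $C=I+b(\xi)W'$. Then $b(\xi)^T\hat gC$ is constant, and both $\hat gC$ and $C^T\hat gC$ have mean $g^0$. On each polytope let $W_N=W(N\xi\cdot x)$ and $C_N=C(N\xi\cdot x)$. For a smooth vector function $\phi$ supported in the interiors of the polytopes,
$$
\mathbf b^*(g_NC_N\phi)\rightharpoonup\mathbf b^*(g\phi)\ \text{ in }L_2,\qquad (g_NC_N\phi,C_N\phi)\to(g\phi,\phi).
$$
Therefore
$$
\mathfrak a_N[u_N]\ge2\operatorname{Re}(\mathbf bu_N,g_NC_N\phi)-(g_NC_N\phi,C_N\phi)\to2\operatorname{Re}(\mathbf bu,g\phi)-(g\phi,\phi).
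$$
Letting $\phi\to\mathbf bu$ in $L_2$ gives (i). For (ii), take $u_N=u+iN^{-1}W_N\phi$. Then $\mathbf bu_N=(\mathbf bu-\phi)+C_N\phi+o(1)$, and a diagonal argument with $\phi\to\mathbf bu$ finishes the proof. ∎

Given a set $\mathscr M$ of materials, its elements are the *laminates of rank $0$*. A laminate of rank at most $R$ is a simple laminate of two laminates of rank at most $R-1$. Each laminate comes with a *composition*, the finitely supported probability measure on $\mathscr M$ that records the volume fractions.

**Lemma 2.** *Let $c_1,c_2$ be isotropic materials with $g_2-g_1$ invertible, and let $\tau>0$. Consider the laminates of $c_1$ and $c_2$ that lie within $\tau$ of $c_1$ and contain a fraction less than $\tau$ of $c_2$. They include a nonempty open subset of $\mathrm{Sym}_m\times\mathbb R$ if $\rho_1\ne\rho_2$, and of $\mathrm{Sym}_m\times\{\rho_1\}$ if $\rho_1=\rho_2$.*

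*Proof.* We use the original symbol $b$. In the planar Maxwell case $m=1$, $\rho=1$ and (4) is the harmonic mean, so the claim is clear. In the other cases, put $Z=(g_2-g_1)^{-1}$ and $\Gamma(\xi)=\Gamma_{g_1}(\xi)$, and let $\mathscr K$ be the convex hull of the matrices $\Gamma(\xi)$.

Take $\Gamma=\sum_{i=1}^Nw_i\Gamma(\xi_i)\in\mathscr K$ with all $w_i>0$. Starting from $c_2$, laminate repeatedly with $c_1$, using the normals $\xi_1,\dots,\xi_{N-1}$. Choose the proportions so that after $i$ steps the fraction of $c_2$ is $\vartheta_i=1-w_1-\dots-w_i$. By (6), the tensor is then
$$
g_1+\vartheta_i\Bigl(Z+\sum_{l\le i}w_l\Gamma(\xi_l)\Bigr)^{-1}.
$$
Now add a fraction $\theta$ of the resulting material to $c_1$, with normal $\xi_N$. By (6), the derivative at $\theta=0$ of the pair (tensor, fraction of $c_2$) is $w_N\bigl((Z+\Gamma)^{-1},1\bigr)$.

Suppose that these vectors span $\mathrm{Sym}_m\times\mathbb R$. Choose a basis among them and make the corresponding additions one after another. The resulting pair is an analytic function of the added fractions, and its differential at the origin is invertible. It maps small positive fractions onto an open set. The density is affine in the fraction of $c_2$, so the lemma follows.

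It remains to show that the affine hull of $\{(Z+\Gamma)^{-1}:\Gamma\in\mathscr K\}$ is $\mathrm{Sym}_m$. The spherical mean $\Gamma_0$ of $\Gamma(\xi)$ lies in the relative interior of $\mathscr K$. The invertible matrix $P=(Z+\Gamma_0)^{-1}$ commutes with the action of $O(d)$. Let $\mathscr L$ be the span of the differences $\Gamma(\xi)-\Gamma_0$. For $A\in\mathscr L$,
$$
(Z+\Gamma_0+tA)^{-1}=P-tPAP+t^2PAPAP+\cdots.
$$
So it suffices to prove that the $O(d)$-invariant space
$$
\mathscr T=\operatorname{span}\{A,\ APA:\ A\in\mathscr L\}
$$
is all of $\mathrm{Sym}_m$.

In the acoustic and Maxwell models, $g_1\Gamma(\xi)$ equals $\xi\xi^T$ and $I-\xi\xi^T$, respectively. Thus $\mathscr L$ consists of all traceless matrices. Since $P$ is scalar, $APA$ has nonzero trace for $A\neq0$, and we are done.

For elasticity, let $\mathcal H_l$ be the module of spherical harmonics of degree $l$. Then $\mathrm{Sym}_m$ is $2\mathcal H_0\oplus\mathcal H_2\oplus\mathcal H_4$ if $d=2$, and $2\mathcal H_0\oplus2\mathcal H_2\oplus\mathcal H_4$ if $d=3$. With $\mu,\varkappa$ the moduli of $c_1$, we have $b(\xi)^Tg_1b(\xi)=\mu I+(\varkappa+\mu-2\mu/d)\,\xi\xi^T$. Hence, for some $\beta\in(0,1)$,
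$$
\langle\Gamma(\xi)e,e\rangle=\mu^{-1}\bigl(|e\xi|^2-\beta\langle e\xi,\xi\rangle^2\bigr),\qquad\Gamma(\xi)I=\mu^{-1}(1-\beta)\,\xi\xi^T.
$$
For a harmonic $\chi$ of positive degree, $A_\chi=\int\chi(\xi)\Gamma(\xi)\,d\xi$ belongs to $\mathscr L$. Note that $P$ acts on traceless $e$ as a nonzero scalar.

If $0\ne\chi\in\mathcal H_4$, then $A_\chi\ne0$, because squares of quadratic forms span all quartic forms. Also $A_\chi I=0$. So $\mathscr T$ contains $\mathcal H_4$ and $A_\chi^2$. Averaging $A_\chi^2$ over $O(d)$ shows that $\mathscr T$ contains the projection onto traceless matrices.

If $0\ne\chi\in\mathcal H_2$, then $A_\chi I$ is nonzero and traceless. This gives a copy of $\mathcal H_2$ that does not annihilate $I$. Moreover $\langle A_\chi PA_\chi I,I\rangle\ne0$, so averaging gives the second copy of $\mathcal H_0$. This settles $d=2$.

If $d=3$, the elements of $\mathrm{Sym}_m$ that annihilate $I$ form a submodule $\mathcal H_0\oplus\mathcal H_2\oplus\mathcal H_4$, and we need its middle term. Take $\chi\in\mathcal H_4$ zonal. On traceless matrices, identified with $\mathcal H_2$, the eigenvalues of $A_\chi$ are proportional to $6,-4,-4,1,1$. Three of these are distinct, so $A_\chi^2$ is not a linear combination of $A_\chi$ and the identity there. But such combinations are the only axially symmetric elements of $\mathcal H_0\oplus\mathcal H_4$. Hence $A_\chi^2$ has a nonzero component in $\mathcal H_2$. ∎

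### 4.2. Continuation of spectral identities

Let $\mathscr U\subset\mathscr G$ be spectrally open. A map $\varphi$ from $\mathscr U$ to a real Banach space is *admissible* if

(a) it is spectrally continuous;

(b) it is analytic with respect to the $L_\infty$ norm;

(c) for each $a\in\mathscr U$ and each smooth real vector field $v$ on $\Omega$, the map $t\mapsto\varphi\bigl(a\circ(\mathrm{id}+tv)^{-1}\bigr)$ is analytic near $t=0$.

The map $p\mapsto a_p$ is continuous into $L_1$. So, by Lemma 1, the set of $p$ with $a_p\in\mathscr U$ is open.

**Theorem 4.** *Let $\varphi$ be admissible and let $a_p\in\mathscr U$. If $\varphi(a_{p'})=0$ for all $p'$ near $p$, then for some $\eta>0$ the map $\varphi$ vanishes on the whole ball*
$$
\mathscr B=\{a\in\mathscr G:\|a-a_p\|_{L_1}<\eta\}.
$$

*Proof.* By Lemma 1 we can choose $\eta$ so that $\mathscr B\subset\mathscr U$. Let $\mathscr M$ be the set of materials that occur in the family and satisfy the bounds defining $\mathscr G$.

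*Step 1: $\varphi$ vanishes on all $\mathscr M$-valued media in $\mathscr B$.*

For families (I) and (A), the members of the family in $\mathscr B$ form a convex set. By (b), applied on segments issuing from $a_p$, $\varphi$ vanishes on this set. Mollification and (a) give the claim. For (A) this already proves the theorem.

For family (S), let $\mathscr D$ be the open set of $C^\infty$ diffeomorphisms $\Psi$ such that $a_p\circ\Psi^{-1}\in\mathscr B$. Put $f(\Psi)=\varphi(a_p\circ\Psi^{-1})$. Since
$$
\Psi+tv=(\mathrm{id}+t\,v\circ\Psi^{-1})\circ\Psi,
$$
property (c) shows that $f$ is analytic on every segment in $\mathscr D$. Every point of $\mathscr D$ has a convex neighborhood. Hence the set of points near which $f$ vanishes identically is both open and closed in $\mathscr D$. It contains the identity, so $f=0$ on the component of the identity.

Let $a\in\mathscr B$ take only the values $c_1,c_2$. Choose a connected open set $U$ with $|c_1-c_2|\,|U|<\eta$ that contains $\{a\ne a_p\}$ and meets both phases of $a_p$ in positive measure. To get one, take a slightly larger open set that includes a density point of each phase, and join its components by thin tubes. This is possible because $d\ge2$.

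Fix $\tau>0$. By the theorems of Lebesgue and Vitali, there are finitely many disjoint closed balls $B_i\subset U$ with $|U\setminus\bigcup B_i|<\tau$, such that $a$ is constant on all but a fraction $\tau$ of each $B_i$. Around density points, choose disjoint closed balls $B_i'\subset U$ such that $a_p$ equals that same constant on all but a fraction $\tau$ of $B'_i$.

The space of configurations of distinct points in $U$ is connected, again because $d\geq2$. We can therefore shrink the balls $B_i'$, move them, and inflate them to the $B_i$, keeping them disjoint and inside $U$. Let $x_i(t)$ and $r_i(t)$ be their centers and radii, chosen to be smooth in $t\in[0,1]$. Take a smooth time-dependent vector field with compact support in $U$ that equals $\dot x_i+(\dot r_i/r_i)(x-x_i)$ on the $i$th ball.

Its flow $\Psi_t$ is the identity outside $U$, so it stays in $\mathscr D$. Thus $f(\Psi_1)=0$. The map $\Psi_1$ takes each $B_i'$ onto $B_i$ by a similarity. Consequently $a_p\circ\Psi_1^{-1}$ and $a$ differ on a set of measure at most $\tau(1+2|\Omega|)$. Letting $\tau\to0$, we obtain $\varphi(a)=0$.

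*Step 2: passage to laminates.*

Let $\mathscr Z$ be the spectral closure in $\mathscr G$ of the set of $\mathscr M$-valued media in $\mathscr B$. By (a), $\varphi=0$ on $\mathscr Z\cap\mathscr U$. Let $a$ be a step medium whose values are laminates of $\mathscr M$, with compositions $\pi_x$. We claim that $a\in\mathscr Z$ if
$$
\int_\Omega\int_{\mathscr M}|c-a_p(x)|\,d\pi_x(c)\,dx<\eta. \tag{7}
$$
For rank $0$ this is immediate. If the ranks are at most $R$, then the layerings $a_N$ of $a$ have ranks at most $R-1$. The left side of (7) for $a_N$ tends to that for $a$, by weak convergence of the indicators of the layers. By induction, $a_N\in\mathscr Z$ for large $N$. Lemma 1 gives $a\in\mathscr Z$.

*Step 3: passage to all media.*

Choose an $\mathscr M$-valued step medium $a'$ with $\|a'-a_p\|_{L_1}<\eta/2$. Apply Lemma 2 to each value $c$ of $a'$. In family (S) the second material is the other phase. In family (I) it is a nearby isotropic material with different moduli, and with a different density if $\mathbb E$ allows one. We obtain open balls $V_c\subset\mathbb E$ consisting of laminates.

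If $\tau$ in Lemma 2 is small, then every step medium with $a(x)\in V_{a'(x)}$ lies in $\mathscr B$ and satisfies (7). So $\varphi$ vanishes on these media. By $L_1$-approximation, it vanishes on all measurable media with $a(x)\in V_{a'(x)}$. These include an $L_\infty$-ball. Since $\mathscr B$ is convex, (b) gives $\varphi=0$ on $\mathscr B$. ∎

### 4.3. Reduction to analytic media

A *chart* consists of a closed box $Q\subset\mathbb R^{d_1}$ with nonempty interior, a compact interval $J\subset(0,\infty)$, a number $\delta>0$, all with rational data, and an integer $r\ge1$. In the Maxwell case we require that $J$ contain no spurious eigenvalue for $k\in Q$.

The *domain* $\mathscr U$ of the chart consists of those $a\in\mathscr G$ such that, for all $k\in Q$, exactly $r$ eigenvalues lie in $J$ and the spectrum is at distance greater than $\delta$ from $\partial J$. It is spectrally open. For $a\in\mathscr U$, define
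$$
y_1(k)=\frac1r\sum_{\lambda_j(k)\in J}\lambda_j(k),\qquad y_2(k)=\sum_{\lambda_j(k)\in J}\bigl(\lambda_j(k)-y_1(k)\bigr)^2.
$$

There are countably many charts, even as $\alpha$ and $\nu$ vary. Every point $(k,E)$ of the dispersion relation of a medium $a$ is *covered* by some chart. By this we mean that $a\in\mathscr U$, $k\in\operatorname{int}Q$, $E\in J$, and $r$ is the multiplicity.

Let $Q_\varrho$ be the open $\varrho$-neighborhood of $Q$ in $\mathbb C^{d_1}$. Let $Y$ be the space of pairs of functions that are continuous on $\overline{Q_\varrho}$, holomorphic in $Q_\varrho$ and real on $Q$. With the supremum norm, it is a separable real Banach space.

**Lemma 3.** *For small $\varrho$, depending only on the chart and on $\alpha,\nu$, the map $\iota:a\mapsto(y_1,y_2)$ is an admissible map from $\mathscr U$ to $Y$.*

*Proof.* Let $\mathcal B(k)=b(D+\bar k)^*g\,b(D+k):H^1\to H^{-1}$, and let $\mathscr C$ be the circle with diameter $J$. By coercivity and the spectral theorem, $(\zeta\rho-\mathcal B(k))^{-1}:H^{-1}\to H^1$ is bounded uniformly in $a\in\mathscr U$, $k\in Q$ and $\zeta\in\mathscr C$. A Neumann series extends this bound to $k\in Q_{2\varrho}$ for small $\varrho$. Consider the operators
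$$
\frac1{2\pi i}\oint_{\mathscr C}\zeta^l(\zeta\rho-\mathcal B(k))^{-1}\rho\,d\zeta,\qquad l=0,1,2. \tag{8}
$$
The first is a Riesz projection of rank $r$, and the others have rank at most $r$. Their traces are therefore holomorphic and uniformly bounded on $Q_{2\varrho}$. On $Q$ the traces are the power sums of the eigenvalues in $J$. So $\iota$ maps into $Y$, and (a) follows from Vitali's theorem.

The same Neumann series allows complex perturbations of $g$ and $\rho$ that are small in $L_\infty$. This gives (b).

For (c), change variables by $\mathrm{id}+tv$, whose Jacobian matrix is $T=I+t\nabla v$. The medium $a\circ(\mathrm{id}+tv)^{-1}$ becomes $a$ again, while $D$ becomes $(T^{-1})^TD$ and $dx$ becomes $\det T\,dx$. The new pencil has the same eigenvalues. As an operator from $H^1$ to $H^{-1}$, it is holomorphic in $(t,k)$ for small $t$. Formula (8) now gives (c). ∎

The same conclusion holds for a pair of charts, with $\iota$ mapping the intersection of their domains into the product of their spaces.

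**Lemma 4.** *Let $\mathscr P'$ be a topological space, $Y$ a separable real Banach space, and $p\mapsto y_p$ a continuous map from $\mathscr P'$ to $Y$. Let $\mathcal F$ be an analytic map from an open subset of $Y\times\mathbb R^N$ to $\mathbb R^l$. Then the following holds for generic $p$. Whenever $\mathcal F(y_p,z)=0$, there is an analytic map $\hat z$, defined near $y_p$ in $Y$, such that $\hat z(y_p)=z$ and*
$$
\mathcal F\bigl(y_{p'},\hat z(y_{p'})\bigr)=0\quad\text{for all }p'\text{ near }p.
$$

*Proof.* We use induction on $N$. Choose a countable base for the domain of $\mathcal F$ consisting of products $V\times B$ of open balls. For each product, the set
$$
\{p:\ y_p\in V,\ \mathcal F(y_p,\cdot)\equiv0\text{ on }B\}
$$
is relatively closed in an open set. Its non-interior points form a nowhere dense set, which we discard. For the remaining $p$, if $\mathcal F(y_p,\cdot)$ vanishes identically near $z$, then the constant map $\hat z=z$ works. This settles $N=0$.

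Otherwise, some derivative $G=\partial_z^\gamma\mathcal F_i$, possibly of order zero, vanishes at $(y_p,z)$ while some $\partial_{z_j}G$ does not. By the implicit function theorem and separability, the set $\{G=0,\ \partial_{z_j}G\ne0\}$ is covered by countably many analytic graphs $z=\chi(y,z')$ with $z'\in\mathbb R^{N-1}$. There are countably many choices of $(\gamma,i,j)$. Apply the induction hypothesis to each of the maps $\mathcal F(y,\chi(y,z'))$, and put $\hat z(y)=\chi(y,\hat z'(y))$. ∎

Consider an analytic system $\mathcal F(\iota(a),z)=0$ associated with a chart or a pair of charts. A *persistent solution* consists of

- a medium $(g,\rho)\in\mathscr U$ with analytic coefficients, such that $\nabla g$ and $\nabla^2g$ vanish at $x=0$;
- an analytic map $h\mapsto z(h)$, defined near zero in $L_\infty(\Omega;\mathrm{Sym}_m)$, such that $\mathcal F\bigl(\iota(g+h,\rho),z(h)\bigr)=0$.

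**Lemma 5.** *If the system has no persistent solution, then for generic $p$ with $a_p\in\mathscr U$ the equation $\mathcal F(\iota(a_p),z)=0$ has no solution.*

*Proof.* Apply Lemma 4 with $y_p=\iota(a_p)$. Suppose that there is a solution for some $p$ outside the exceptional set. Then $\varphi(a)=\mathcal F\bigl(\iota(a),\hat z(\iota(a))\bigr)$ is admissible on a spectral neighborhood of $a_p$. By Theorem 4, it vanishes on a ball $\mathscr B$.

This ball contains a smooth medium that is constant near $x=0$. Approximate it in $C^2$ by a trigonometric polynomial, and correct the $2$-jet at $0$ by a small trigonometric polynomial. The result $(g,\rho)$ still lies in $\mathscr B$. Together with $z(h)=\hat z(\iota(g+h,\rho))$, it is a persistent solution. ∎

We apply Lemma 5 to five systems. The quasimomenta range over the interiors of their boxes, the auxiliary unknowns $e,f$ lie in $\mathbb R^{d_1}$, and the open conditions specify the domain of $\mathcal F$.

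- **(E1)** $r\ge2$: $\ y_2(k)=0$, $\nabla y_1(k)=0$ and $\nabla^2y_2(k)=0$.
- **(E2)** $r=1$ and $e\ne0$: $\ \nabla y_1(k+se+s^2f)=O(s^3)$ as $s\to0$.
- **(E3)** $r\ge2$: $\ y_2(k)=0$, and also $\det\nabla^2y_2(k)=0$ if $(r,d_1)=(2,3)$.
- **(E4)** $r=1$, $e\ne0$ and $2k\notin\Lambda^*$: $\ \nabla y_1(k)=0$ and $\nabla^2y_1(k)e=0$.
- **(E5)** Two charts with $r=1$, and $\tilde k\pm k\notin\Lambda^*$: $\ \nabla y_1(k)=\nabla\tilde y_1(\tilde k)=0$ and $y_1(k)=\tilde y_1(\tilde k)$.

### 4.4. Analytic media

We first recall some perturbation theory [Ka]. For the medium $(g+th,\rho)$, choose an orthonormal basis of the range of the Riesz projection, analytic in $(k,t)$. In this basis the fiber operator is an analytic Hermitian $r\times r$ matrix $M(k,t)$.

The equation $y_2(k)=0$ says that $M(k,0)=E\,I$ for some $E$. At such a point, $\frac12\nabla^2y_2$ is the Gram matrix of the traceless parts of the $\partial_{k_l}M$. Let $u_j$ be the basis at this point, and put $\psi_j=e^{ik\cdot x}u_j$ and $F_j=b(D)\psi_j$. Then
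$$
\partial_tM_{ij}=(hF_j,F_i),\qquad\partial_{k_l}M_{ij}=(g\,b_l\psi_j,F_i)+(gF_j,b_l\psi_i). \tag{9}
$$
In the Maxwell case the $\psi_j$ are divergence-free, so the added component of $F_j$ is zero.

We also use the theorem that solutions of a linear elliptic system with analytic coefficients and analytic right-hand side are analytic [MN].

**Lemma 6.** *The systems* (E1) *and* (E2) *have no persistent solutions.*

*Proof.* In each case we evaluate a persistent solution at $th$ and differentiate in $t$.

*System* (E1). Here $M(k(t),t)=E(t)I$ and $\nabla_kM=0$ along the solution. So $(hF_j,F_i)=E'(0)\delta_{ij}$ for every $h$. Take $h=\phi\,vv^T$ with $\phi$ an arbitrary real function and $v\in\mathbb R^m$. Then, pointwise,
$$
|v\cdot F_1|=|v\cdot F_2|,\qquad(v\cdot F_1)\overline{(v\cdot F_2)}=0.
$$
Thus $F_1=0$, which contradicts $(gF_1,F_1)=E>0$.

*System* (E2). Write $\lambda=M$ and $\kappa(s,t)=k(t)+se(t)+s^2f(t)$. The analytic function $(\nabla_k\lambda)(\kappa(s,t),t)$ is divisible by $s^3$. Hence $\lambda(\kappa(s,t),t)-\lambda(k(t),t)$ is divisible by $s^4$. Differentiating in $t$, we find that
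$$
(\partial_t\lambda)(\kappa(s,0),0)=\mathrm{const}+O(s^3). \tag{10}
$$

The curve $\kappa(s)=\kappa(s,0)=k+se+s^2f$ does not depend on $h$. Let $u(s)$ be an analytic family of normalized eigenfunctions along it. Put $G(s)=b(D+\kappa(s))u(s)$ and $\sigma(s)=gG(s)$. In the rest of this proof, subscripts on $u$, $G$ and $\sigma$ denote Taylor coefficients in $s$. These coefficients are analytic functions on $\Omega$.

By (9) and (10), for all $v\in\mathbb R^m$ and at every point of $\Omega$,
$$
\operatorname{Re}\bigl[(v\cdot G_1)\overline{(v\cdot G_0)}\bigr]=0,\qquad|v\cdot G_1|^2+2\operatorname{Re}\bigl[(v\cdot G_2)\overline{(v\cdot G_0)}\bigr]=0. \tag{11}
$$
We claim that $G_1\in i\mathbb R\,G_0$ at every point. Write $G_j=G_j'+iG_j''$. The first identity says that
$$
(v\cdot G_0')(v\cdot G_1')+(v\cdot G_0'')(v\cdot G_1'')=0
$$
as a polynomial in $v$. If $G_0'$ and $G_0''$ are linearly independent, unique factorization gives $G_1'=-\vartheta G_0''$ and $G_1''=\vartheta G_0'$ for a real $\vartheta$, as claimed. If they are dependent, we may multiply all the $G_j$ by one unimodular number and assume that $G_0$ is real. The second identity then shows that $v\cdot G_1=0$ whenever $v\cdot G_0=0$. So $G_1\in\mathbb C\,G_0$, and the first identity gives the claim.

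Thus $\sigma_1=0$ outside $O=\{\sigma_0\ne0\}$, and $\sigma_1=i\vartheta\sigma_0$ on $O$ with $\vartheta$ real and smooth. The set $O$ is nonempty because $E>0$. The terms of order $s$ in the eigenvalue equation and in the definition of $G$ are
$$
b(D+k)^*\sigma_1+b(e)^*\sigma_0=E\rho u_1,\qquad G_1=b(D+k)u_1+b(e)u_0. \tag{12}
$$
On $O$, put $w=u_1-i\vartheta u_0$. The first equation in (12) becomes
$$
E\rho w=b(e+\nabla\vartheta)^*\sigma_0. \tag{13}
$$

We show that $w=0$ by means of the energy flux $j_l(s)=\operatorname{Re}\langle b_lu(s),\sigma(s)\rangle$. It is divergence-free, because
$$
\sum_l\partial_l\langle b_lu,\sigma\rangle=i\langle G,gG\rangle-i\lambda\rho|u|^2
$$
is purely imaginary. By (9), $2\int_\Omega e\cdot j(s)=e\cdot\nabla\lambda(\kappa(s))=O(s^3)$. Hence $\mathbf j=\partial_sj|_{s=0}$ satisfies
$$
\operatorname{div}\mathbf j=0,\qquad\int_\Omega e\cdot\mathbf j=0,\qquad|\mathbf j|\le C\varsigma,
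$$
where $\varsigma=(|\sigma_0|^2+|\sigma_1|^2)^{1/2}$. The function $\varsigma$ is Lipschitz and is positive exactly on $O$. On $O$ we have $\mathbf j_l=\operatorname{Re}\langle b_lw,\sigma_0\rangle$. So (13) gives
$$
\mathbf j\cdot(e+\nabla\vartheta)=E\rho|w|^2.
$$

Let $\vartheta_R$ be the truncation of $\vartheta$ at the levels $\pm R$. Let $\chi$ be a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Testing $\operatorname{div}\mathbf j=0$ against the Lipschitz function $\chi(\varsigma/\tau)\vartheta_R$, we get
$$
\Bigl|\int_{O\cap\{|\vartheta|<R\}}\chi(\varsigma/\tau)\bigl(E\rho|w|^2-e\cdot\mathbf j\bigr)\Bigr|\le CR\,\bigl|\{\tau<\varsigma<2\tau\}\bigr|.
$$
Let $\tau\to0$ and then $R\to\infty$. By monotone and dominated convergence,
$$
\int_OE\rho|w|^2=\int_Oe\cdot\mathbf j=\int_\Omega e\cdot\mathbf j=0.
$$

So $u_1=i\vartheta u_0$ on $O$. The second equation in (12) now reads $b(e+\nabla\vartheta)u_0=0$. Choose a ball in $O$ on which $u_0\ne0$. By ellipticity, $\nabla\vartheta=-e$ there, so
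$$
u_1=i(\mathrm{const}-e\cdot x)\,u_0
$$
on a ball in $\Xi$. By analyticity this holds on all of $\Xi$. The left side is periodic and the right side is unbounded, which is a contradiction. ∎

In the rest of this subsection the model is classical, and $(g,\rho)$ is a real medium as in the definition of a persistent solution. Let $B\subset\Xi$ be a small ball centered at $0$. For $E>0$, put $\mathcal L=b(D)^*g\,b(D)-E\rho$. This operator is real, symmetric and elliptic, so it has a real symmetric classical parametrix $\mathcal R$ in $B$. Set
$$
\mathcal Q=b(D)\mathcal R\,b(D)^*,
$$
keeping only the original $m\times m$ block in the Maxwell case. Then $\mathcal Q$ is a real symmetric pseudodifferential operator of order zero, with principal symbol $\Gamma_{g(x)}(\xi)$.

**Lemma 7.** *Let $F_1,\dots,F_N$ be analytic $\mathbb C^m$-valued functions on $\Xi$, and let $\gamma$ be a Hermitian $N\times N$ matrix. Suppose that the quadratic form*
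$$
h\mapsto\sum_{i,j}\gamma_{ij}(\mathcal Q\,hF_j,hF_i),\qquad h\in C_0^\infty(B;\mathrm{Sym}_m),
$$
*agrees, on a subspace of finite codimension, with a form that has a smooth kernel. Then*
$$
K(x,x')=\operatorname{Re}\sum_{i,j}\gamma_{ij}\overline{F_i(x)}\,F_j(x')^T
$$
*vanishes on $\Xi\times\Xi$.*

*Proof.* The difference of the two forms vanishes on a subspace of finite codimension. It is therefore given by a symmetric operator of finite rank from $C_0^\infty$ to $C^\infty$, and such an operator has a smooth kernel. So the form in the statement has a smooth kernel. Polarize it and insert $\phi\,vv^T$ and $\phi'\,v'v'^T$, where $v,v'\in\mathbb R^m$. It follows that
$$
\bigl(v^T\mathcal Q(x,x')v'\bigr)\bigl(v^TK(x,x')v'\bigr) \tag{14}
$$
extends smoothly across the diagonal.

We use the standard expansion of the kernel of a classical pseudodifferential operator; see [Ta, Chapter 7]. Let $w$ be a unit vector. If $d=3$, then as $t\to0$ from either side,
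$$
\mathcal Q(x,x+tw)=|t|^{-3}Q_0(x,w)+O(t^{-2}).
$$
Here $Q_0(x,\cdot)$ comes from the inverse Fourier transform of the even function $\Gamma_{g(x)}$. It is not identically zero, because the range of $b(\xi)$ depends on $\xi$, so that $\Gamma_{g(x)}$ is not constant.

If $d=2$, then as $t\to0+$,
$$
\mathcal Q(x,x+tw)=t^{-2}Q_0(x,w)+t^{-1}Q_1(x,w)-\ell(x)\log t+O(1).
$$
Here $(2\pi)^2\ell(x)$ is the integral over the unit circle of the symbol of order $-2$. Since $\nabla g$ and $\nabla^2g$ vanish at $0$, that symbol at $x=0$ is the $m\times m$ block of $E\rho\,b(b^Tgb)^{-2}b^T$. It is nonnegative and nonzero, so $\ell(x)\ne0$ near $0$.

Suppose that $K\not\equiv0$. By analyticity, for a dense set of $(x,w,v,v')$ the function $t\mapsto v^TK(x,x+tw)v'$ has finite order $l\ge0$ at $t=0$. Choose such a point at which also $v^TQ_0(x,w)v'\ne0$ if $d=3$, or $v^T\ell(x)v'\ne0$ if $d=2$. Now restrict (14) to $x'=x+tw$.

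If $d=3$, its leading term is a nonzero multiple of $t^{l-3}\operatorname{sgn}t$. If $d=2$, it is the sum of a Laurent polynomial, a nonzero multiple of $t^l\log t$, and $O(t^l)$. Neither is possible for a smooth function. ∎

**Lemma 8.** *For the classical models, the systems* (E3), (E4) *and* (E5) *have no persistent solutions.*

*Proof.* Consider $h\in C_0^\infty(B;\mathrm{Sym}_m)$ such that the quasimomenta and the energy of the persistent solution have zero first derivative in the direction $h$. These $h$ form a subspace of finite codimension. In each case we verify the hypothesis of Lemma 7 with a nonzero $K$.

Let $R_k$ be the reduced inverse of $\mathcal B(k)-E\rho$, conjugated by $e^{ik\cdot x}$ and restricted to $B$. If $r=1$ or $\partial_tM=0$, second-order perturbation theory gives
$$
\tfrac12\partial_t^2M_{ij}=-\bigl(b(D)R_k\,b(D)^*hF_j,\ hF_i\bigr). \tag{15}
$$
The operator $\mathcal LR_k-I$ has a smooth kernel. By elliptic regularity, so does $R_k-\mathcal R$. We may therefore replace $b(D)R_kb(D)^*$ in (15) by $\mathcal Q$, up to a form with smooth kernel.

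We shall also use the following observation. If the $F_j$ and the $\overline{F_j}$ together are linearly independent, then $K=0$ implies $\gamma=0$. This is the case when $2k\notin\Lambda^*$ and the $F_j$ are linearly independent generalized eigenfunctions of the lattice translations with quasimomentum $k$. Indeed, their conjugates then have the different quasimomentum $-k$.

*System* (E3). Differentiating $M(k(t),t)=E(t)I$ once gives $\partial_tM=0$. Differentiating twice shows that $\partial_t^2M$ lies in the real span of $I$ and the $\partial_{k_l}M$. Since $d_1\le3$, the equations (E3) ensure that this span is a proper subspace of the Hermitian matrices. So there is a Hermitian $\gamma\ne0$ such that $\sum\gamma_{ij}N_{ij}=0$ for all $N$ in the span. By (15), Lemma 7 applies to any such $\gamma$.

If $2k\notin\Lambda^*$, then $K\ne0$ by the observation, because $(gF_j,F_i)=E\delta_{ij}$. If $2k\in\Lambda^*$, we can take the $\psi_j$ real. The $F_j$ are then purely imaginary, and by (9) the matrices $\partial_{k_l}M$ have zero diagonal. So we may choose $\gamma=\operatorname{diag}(1,-1,0,\dots,0)$, and again $K\ne0$.

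*System* (E4). Freeze $e$ at its value for $t=0$, and differentiate $e\cdot\nabla_k\lambda(k(t),t)=0$ twice. Since $k'(0)=0$ and $\nabla_k^2\lambda\,e=0$, we get $e\cdot\nabla_k\partial_t^2\lambda=0$.

Now write (15) at the point $k+se$, with energy $\lambda(k+se)$, and differentiate at $s=0$. The energy has zero derivative, so $\mathcal L\dot R$ has a smooth kernel, and hence so does $\dot R$. Thus Lemma 7 applies to the pair $F,\dot F$, with $\gamma_{12}=\gamma_{21}=1$ and $\gamma_{11}=\gamma_{22}=0$. The function $\dot F$ is $i(e\cdot x)F$ plus a Bloch function of quasimomentum $k$. It is unbounded, so $F$ and $\dot F$ are independent. The observation gives $K\ne0$.

*System* (E5). Differentiating the equality of the two critical values twice gives $\partial_t^2\lambda=\partial_t^2\tilde\lambda$. The two points have the same energy, and hence the same $\mathcal Q$. So Lemma 7 applies to $F,\tilde F$ with $\gamma=\operatorname{diag}(1,-1)$. As functions of $x'$, the two terms of $K$ have quasimomenta $\pm k$ and $\pm\tilde k$, so they cannot cancel. The first is nonzero, since its trace on the diagonal is $|F|^2$. Thus $K\ne0$. ∎

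### 4.5. Proofs of the main results

*Proof of Theorems 1 and 2.* Apply Lemmas 5 and 6 to (E1) and (E2), for all $\alpha$, $\nu$ and all charts. Only countably many meagre sets are discarded, so for a generic medium neither system has a solution.

Let $(k,E)$ be an extremal point of such a medium, and take a chart that covers it. The matrix $M-E$ vanishes at $k$ and is semidefinite, with a fixed sign, near $k$. Hence $\nabla_kM=0$ at $k$. If $r\ge2$, this gives a solution of (E1). So $r=1$.

Suppose that the Hessian $S=\nabla^2\lambda(k)$ has a null vector $e\ne0$. Since $k$ is a local extremum, the cubic form $\nabla^3\lambda(k)$ vanishes on $\ker S$. By polarization, the vector $\nabla^3\lambda(k)[e,e,\cdot\,]$ is orthogonal to $\ker S$. It therefore equals $-2Sf$ for some $f$, and $(k,e,f)$ solves (E2). This contradiction shows that the medium is regular.

For Theorem 1, use Lemmas 5 and 8 to exclude (E3)–(E5) as well. At a multiple point, the failure of (E3) means that $r=2$, $d_1=3$ and $\nabla^2y_2>0$. Since $2y_2$ is the squared distance between the branches, this is (G1).

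A degenerate critical point with $2k\notin\Lambda^*$ would solve (E4). If $2k\in\Lambda^*$, the branch is even about $k$, because the operator is real. A degenerate critical point would then solve (E2) with $f=0$. This proves (G2). Finally, a violation of (G3) would solve (E5) for a pair of charts with common $\alpha$ and $\nu$. ∎

*Proof of Theorem 3.* The dispersion relation is covered by countably many graphs of Lipschitz branches. Suppose that the gradient of a branch $\lambda$ vanishes on a set of positive measure. Then a single chart covers $(k,\lambda(k))$ for all $k$ in a subset of positive measure. On that subset $y_2=0$, and $\nabla y_1=0$ almost everywhere. By analyticity, $y_2\equiv0$ and $y_1$ is constant on $Q$, which contradicts regularity.

So every branch has nonzero gradient almost everywhere. Preimages of null sets under the branches are therefore null, and the positive spectrum is absolutely continuous.

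By scaling, (1) is equivalent to
$$
\Bigl\|(\mathcal A-E-\varepsilon^2\zeta)^{-1}-\sum_j\mathcal W^1_j(\mathcal A^0_j-\varepsilon^2\zeta)^{-1}(\mathcal W_j^1)^*\Bigr\|\le C\varepsilon^{-1}. \tag{16}
$$
By Poisson summation, the Gelfand transform of $\mathcal W_j^1f$ at $k_j+\xi$, for $\xi\in\Omega_1^*$, is $\hat f(\xi)u_j$. So the $j$th term of the sum has the fibers
$$
\bigl(\tfrac12\langle S_j\xi,\xi\rangle-\varepsilon^2\zeta\bigr)^{-1}\Pi(k_j),
$$
where $\Pi(k)$ is the eigenprojection of the branch through $(k_j,E)$. These fibers are uniformly bounded away from $k_j$. The fibers of the first operator in (16) are uniformly bounded away from all the $k_j$, and near $k_j$ they equal
$$
\bigl(\lambda(k_j+\xi)-E-\varepsilon^2\zeta\bigr)^{-1}\Pi(k_j+\xi)+O(1).
$$
Since $S_j$ is definite and $\zeta\notin\Sigma$, both denominators have modulus at least $C^{-1}(|\xi|^2+\varepsilon^2)$. They differ by $O(|\xi|^3)$, and the projections differ by $O(|\xi|)$. The fibers in (16) are thus bounded by
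$$
C+\frac{C|\xi|}{|\xi|^2+\varepsilon^2}\le\frac{C'}{\varepsilon}.\qquad∎
$$
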